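# Restricted Reachability and Tight Cuts: Even Directed Cycles and Pólya's Permanent Problem in Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

The *even cycle problem* asks whether a digraph has a directed cycle of even length. It is polynomially equivalent to Pólya's question of when a permanent can be turned into a determinant by changing signs, and to recognising sign-nonsingular matrices. Robertson, Seymour and Thomas, and independently McCuaig, proved that these problems are polynomial. The algorithm of Robertson, Seymour and Thomas takes $O(n^3)$ time.

In this paper we decide the even cycle problem in deterministic *linear* time, and we report an even cycle in $O(n+m\log m)$ time. Given one perfect matching, we also solve Pólya's problem and test sign-nonsingularity in linear time. Like the *hydrostructure* of Cairo et al., our first step certifies a bottleneck by a cut obtained from restricted reachability. Applied to the edges of a perfect matching, this step decomposes a bipartite graph into braces in two passes. We then prove that the separators needed inside a Pfaffian brace are almost impossible to cross, which lets us find all of them by local searches in one lean tree decomposition.

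## 1 Introduction

Many graph problems were first solved through a structure theorem, with an algorithm that finds one separation at a time and recurses. For triconnected components, such algorithms were later replaced by linear-time ones that find all separations together. We take this step for the parity of directed cycles. An *odd* directed cycle is easy to find, since every odd closed walk contains one. An *even* closed walk may consist of two odd cycles, and so it proves nothing.

**State-of-the-art for even cycles.** Pólya [18] asked when the signs of some entries of a 0/1 matrix can be changed so that the new determinant equals the old permanent. Little [14] characterised these matrices by a forbidden structure, and Seymour and Thomassen [20] gave a corresponding theorem for digraphs. Vazirani and Yannakakis [21] proved that Pólya's problem and the even cycle problem are polynomially equivalent. The same question underlies sign-solvable linear systems [4].

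Robertson, Seymour and Thomas [19] and McCuaig [16] resolved it by a structure theorem, from which [19] derives an $O(n^3)$-time algorithm. Björklund, Husfeldt and Kaski [2] later found a shortest even cycle in randomised polynomial time, with a larger exponent. To our knowledge, no subquadratic algorithm for the decision problem was known, even for sparse digraphs.

**Cuts as certificates.** In genome assembly, Cairo et al. [6] replaced forbidden paths by a cut-like certificate, the *hydrostructure*. It records what can be reached, forwards and backwards, without traversing a given walk. The part lying in neither set is a DAG of strongly connected components, called the *river*. The reachable sets are nested along a bridge-like walk, so one traversal computes all of them.

Similar cuts arise for perfect matchings. A node of a digraph corresponds to a matching edge of a bipartite graph, and the cuts certifying that the node is a bottleneck are the *tight cuts* of matching theory [15].

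**Limitations of the existing algorithms.** The structure theorem has two stages. Tight cuts reduce the graph to *braces*, and four-node separators called *trisectors* reduce a brace to planar graphs. In both stages, recursing on unbalanced separations costs quadratic time.

Separators leaving at least three components can be listed quickly when they have size three in a 3-connected graph [8], or when they are small minimum separators [10]. Trisectors need not be minimum separators, because a brace can have nodes of degree three. Finally, a failed planarity test does not itself provide an even cycle.

**Formulation of the problems.** We treat all variants through signings.

**Definition 1.1 (Pólya signing).** A *signing* of a bipartite graph is a map $\sigma:E\to\mathbb Z_2$. The *sign* of a perfect matching $M$ is $\operatorname{sgn}(M)(-1)^{\sigma(M)}$, where $M$ is read as a permutation and $\sigma(M)=\sum_{e\in M}\sigma(e)$. The signing is *Pólya* if all perfect matchings have the same sign. Otherwise the signed graph is *mixed*. A bipartite graph is *Pfaffian* if it has a Pólya signing.

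**Remark 1.2.** Pólya's problem asks for a Pólya signing of the support graph of a matrix. A square matrix is sign-nonsingular iff its support has a perfect matching and its own signs are Pólya [4].

For these problems we assume that one perfect matching is given. Otherwise it can be found in $m^{1+o(1)}$ time [3]. Some matching computation is unavoidable, since the disjoint union of $G$ and $K_{3,3}$ is Pfaffian iff $G$ has no perfect matching. The even cycle problem needs no such assumption.

## 2 Contributions

All our algorithms are deterministic and run on a word RAM.

**Optimal decision algorithms.** Our main result settles the complexity of the even cycle problem.

**Theorem 2.1.** *Given a bipartite graph with $m$ edges and a perfect matching, in $O(m)$ time we can*

- *(a) compute a Pólya signing, or report that none exists, and*
- *(b) decide whether a given signing is Pólya.*

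*In particular, we can decide in $O(n+m)$ time whether a digraph has an even directed cycle.*

**Reporting a cycle.** Plain self-reduction would call Theorem 2.1 once per arc. We show that logarithmically many calls suffice to halve the instance.

**Theorem 2.2.** *Given a mixed graph and a perfect matching, we can find two perfect matchings of opposite sign in $O(m\log m)$ time. In particular, an even directed cycle can be found in $O(n+m\log m)$ time whenever one exists.*

| Problem | Bound from [19] | New result |
|---|---|---|
| Even cycle, decision | $O(n^3)$ | $O(n+m)^*$ |
| Pólya signing, matching given | $O(n^3)$ | $O(m)^*$ |
| Sign-nonsingularity, matching given | $O(n^3)$ | $O(m)^*$ |
| Even cycle, search | polynomial | $O(n+m\log m)$ |

*Table 1: Running times. Optimal bounds are marked by $^*$.*

**Techniques and their origins.** Section 4 computes the braces from restricted reachability, a notion that also appears in [6]. The connection between strong articulation points and dominators is due to Italiano, Laura and Santaroni [11]. Our two passes resemble the two levels of auxiliary graphs of Georgiadis et al. [7].

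Sections 5 and 6 combine a rigidity property of trisectors (Lemma 5.5) with Korhonen's lean tree decompositions [13]. Section 7 rests on the fact that deleting nodes within one planar part preserves being Pfaffian (Lemma 7.2).

Lemma 4.2 is known [20, 21]. Lemmas 5.2–5.4 and the compatibility of different trisectors are essentially in [19]. We prove them in the forms that we need.

## 3 Preliminaries

**Graph Notations.** Bipartite graphs have colour classes $A$ and $B$. For a node set $Y$ we write $Y_A=Y\cap A$ and $Y_B=Y\cap B$, and $N(Y)$ for its neighbours outside $Y$. The set is *balanced* if $|Y_A|=|Y_B|$.

A *separation* $(S,Z,S')$ partitions the nodes so that no edge joins $S$ to $S'$. Its *order* is $|Z|$. It *divides* a set that meets both $S$ and $S'$. The *adhesion* of an edge of a tree decomposition is the intersection of its two bags. We abbreviate strongly connected component by SCC, and we discard loops.

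A *brace* is a bipartite graph with $|A|=|B|=h\ge2$ in which any nonempty $Y\subseteq A$ and $Y'\subseteq B$ with no edge between them satisfy $|Y|+|Y'|\le h-2$. Equivalently, every nonempty subset $Y$ of a colour class satisfies
$$|N(Y)|\ge\min(|Y|+2,\ h).\tag{1}$$
This is the neighbourhood form of 2-extendability [17]. For $h\ge3$ all degrees are at least three. A *trisector* of a brace $G$ is a balanced set $X$ of four nodes such that $G-X$ has at least three components.

**Signing Notations.** Exchanging a perfect matching along an alternating cycle $Q$ of length $2\ell$ multiplies its sign by $(-1)^{\ell+1+\sigma(Q)}$. The following facts are immediate.

- **(S1)** For any fixed perfect matching $M$, a signing is Pólya iff every $M$-alternating cycle $Q$ of length $2\ell$ has $\sigma(Q)\equiv\ell+1$.
- **(S2)** A Pólya signing of $G$ remains Pólya on spanning subgraphs, and on $G[Y]$ whenever $G-Y$ has a perfect matching.
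- **(S3)** A *flip* adds $1$ to all edges at one node, and preserves being Pólya. Any two signings of a forest differ by flips, as do two signings of a 4-cycle with equal sums.

For a digraph $D$, the bipartite graph $G(D)$ has nodes $v^+\in A$ and $v^-\in B$, a matching edge $v^+v^-$ for each node $v$, and an edge $u^+v^-$ for each arc $(u,v)$. Every bipartite graph with a perfect matching arises in this way.

After flips the matching edges have value $0$, so we can regard a signing as defined on arcs. By (S1), it is Pólya iff every directed cycle $Q$ satisfies
$$\sigma(Q)\equiv|Q|+1\pmod 2.\tag{2}$$
Thus $D$ has no even cycle iff the zero signing is Pólya. Merging parallel arcs or edges does not affect being Pfaffian, since their values can be copied.

We use the following published results.

**Theorem 3.1.**

- *(a) (Structure [16, 19]) A Pfaffian brace with no trisector is planar or is the Heawood graph, which has 14 nodes and no 4-cycle.*
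- *(b) (Planar Graphs [9, 12]) Planarity can be tested, and an embedding found, in linear time. For a plane bipartite graph we can compute in linear time a Pólya signing in which every 4-cycle bounding an inner face has odd sum.*
- *(c) (Dominators [1, 5]) The dominator tree of a rooted digraph can be computed in linear time.*
- *(d) (Lean Decompositions [13]) For any graph we can compute in linear time a tree decomposition with adhesions of size at most four, with the following property. For every bag and every separation $(S,Z,S')$ of order at most four, one of $S\cup Z$ and $S'\cup Z$ contains at most four nodes of the bag.*

Part (a) is the trisum theorem applied to a brace that is not a trisum. Part (d) is the case $k=5$ of the algorithm for $k$-lean tree decompositions.

## 4 Dominators and Tight Cuts

A node is a bottleneck if it is the only way back from one part of the digraph to another. We record this as a cut (see Appendix A for the proofs of this section).

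**Definition 4.1 (Split).** A *split* $(U,v,W)$ of $D$ partitions the nodes other than $v$ into nonempty sets $U,W$ with no arc from $W$ to $U$. The digraph $D_U$ is obtained by contracting $W\cup\{v\}$ into $v$, and $D_W$ by contracting $U\cup\{v\}$ into $v$.

A node set $S$ of a bipartite graph is *tight* if $|S_A|=|S_B|+1$ and $N(S_B)\subseteq S$, or if the same holds with the colours exchanged. Every edge leaving $S$ starts in its majority colour, and each perfect matching contains exactly one such edge.

A split gives the tight set $\{v^+\}\cup\{u^+,u^-:u\in U\}$. Contracting this set gives $G(D_W)$, and contracting its complement gives $G(D_U)$. Conversely, for any perfect matching, a tight set with at least three nodes on each side defines a split at the matching edge leaving it.

**Lemma 4.2.** *Let $(U,v,W)$ be a split of $D$.*

- *(a) Given Pólya signings of $D_U$ and $D_W$, assigning to each arc the sum of the values of its images gives a Pólya signing of $D$.*
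- *(b) If $D$ is strongly connected and Pfaffian, so are $D_U$ and $D_W$.*

Now let $D$ be strongly connected, with at least two nodes and a root $r$. The following sets resemble the rooted form of the restricted reachability of [6], whose notation we use.

**Definition 4.3.** The set $R^+(v)$ consists of the nodes reachable from $r$ without using $v$. The set $R^-(v)$ consists of the nodes reaching $r$ without using $v$. Both are empty for $v=r$. We put $\Delta(v)=V\setminus R^+(v)$.

**Properties.** Every arc entering $\Delta(v)$ ends in $v$. The sets $\Delta(v)$ are the subtrees of the dominator tree, so one tree stores all these cuts. For each arc $(x,y)$ with $y\ne r$, the parent of $y$ is an ancestor of $x$, possibly $x$ itself.

The *river* of a node $d$ is the digraph on its children that has an arc $(c,c')$ whenever $D$ has an arc from $\Delta(c)$ to $c'$. As in [6], we view it as a DAG of SCCs. Each such SCC $C$ defines a *piece* $D_C$. To form it, contract $\Delta(c)$ into $c$ for every $c\in C$, and contract all remaining nodes into a new root.

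**Lemma 4.4.**

- *(a) (Decomposition) The pieces arise from $D$ by repeated splits.*
- *(b) (Avoidance) In $D_C$, the set $C$ induces a strongly connected digraph. For distinct $c,c'\in C$, the root reaches $c'$ without using $c$.*
- *(c) (Size) With parallel arcs merged, all pieces can be built in $O(m)$ time. Pólya signings of the pieces yield one of $D$ in $O(m)$ time.*

**Implementation.** One pass removes the bottlenecks seen by $R^+$. A second pass, on the reverse of every piece, removes those seen by $R^-$ and creates no new ones.

**Theorem 4.5.** *In $O(m)$ time, $G(D)$ can be decomposed by repeated splits into simple braces of total size $O(m)$. It is Pfaffian iff all these braces are, and their Pólya signings yield one of $G(D)$ in $O(m)$ time.*

*We also obtain a tree on the braces, with one edge per split. Each node of $G(D)$ survives in exactly one brace. Every other node $x$ of a brace is the contraction of a tight set $S_x$, consisting of the nodes that survive beyond one incident tree edge.*

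For a surviving node $x$ we put $S_x=\{x\}$.

## 5 Trisectors in Braces

Inequality (1) leaves little freedom to small separators (see Appendix B for the proofs of this section).

**Lemma 5.1.** *Let $(S,Z,S')$ be a separation of order at most four in a brace $G$.*

- *(a) If each of $S,S'$ contains both colours, then $|Z|=4$, $N(S)=Z$ and $|S_A|-|S_B|=|Z_B|-2$.*
- *(b) If $G$ has at least ten nodes and $|S|,|S'|\ge3$, then $|Z|=4$ and every component of $G-Z$ has neighbourhood $Z$.*

The part behind a balanced separator acts on perfect matchings like a 4-cycle on that separator. The next three lemmas make this precise.

**Lemma 5.2 (Sides).** *Let $X$ be a balanced four-node set in a brace $G$. Let $K$ be the union of at least one, but not all, components of $G-X$.*

- *(a) We have $N(K)=X$. The graph $G[K]$ has a perfect matching, as does $G[K\cup\{a,b\}]$ for all $a\in X_A$ and $b\in X_B$.*
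- *(b) If $X$ induces a 4-cycle, then $G[K\cup X]$ is a brace, and it is Pfaffian if $G$ is.*

**Lemma 5.3 (Gluing).** *Let $J'$ be a Pólya-signed graph on the disjoint union of $K$ and $X$, where $X$ induces a 4-cycle and $J'[K]$ has a perfect matching. Let $X_0\subseteq X$. Let $J$ be a signed bipartite graph with $J[K\cup X_0]=J'[K\cup X_0]$, including signs, and $N_J(K)\subseteq X_0$. If the signing of $J-K$ is Pólya, so is that of $J$.*

**Lemma 5.4 (Completion).** *A Pfaffian brace $G$ has no $K_{2,3}$ subgraph, and each 4-cycle has odd sum in every Pólya signing. If $X$ is a trisector of $G$, then*

- *(a) adding the missing edges of the 4-cycle on $X$ gives a Pfaffian brace, and*
- *(b) no node outside $X$ has two neighbours in $X$, and each component of $G-X$ has at least four nodes.*

A separator dividing a trisector must spend a node in each of its components. With four nodes it can then cut off almost nothing.

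**Lemma 5.5 (Rigidity).** *If a separation $(S,Z,S')$ of order at most four divides a trisector of a Pfaffian brace, then $\min(|S|,|S'|)\le2$.*

Hence all trisectors can be used simultaneously. For a Pfaffian brace $G$, let $G^+$ be obtained by completing every trisector to a 4-cycle. Fix a node $\rho$ lying in no trisector. A *branch* is a component of $G-X$ avoiding $\rho$, for some trisector $X$.

For a branch $K$, let $K^\circ$ be $K$ minus all branches properly contained in it. The *cell* of $K$ is $G^+[K^\circ\cup N(K)]$. The *root cell* is $G^+$ minus all branches.

**Lemma 5.6 (Cells).**

- *(a) The graph $G^+$ is a Pfaffian brace, and $\rho$ exists. Any two branches are nested, or are disjoint and non-adjacent.*
- *(b) Delete the sets $K^\circ$ from $G^+$ in order of nondecreasing $|K|$. At the turn of $K$, the set $N(K)$ is still present, and $K^\circ$ is a component of the current graph minus $N(K)$.*
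- *(c) Every cell $P$ is a Pfaffian brace with no trisector. Each component of $G^+-V(P)$ is a component of $G-X$ for a trisector $X\subseteq V(P)$, and $P-X$ is connected.*

## 6 Computation of the Cells

By Theorem 3.1(a), the cells are planar apart from the Heawood graph, so it remains to find them. Braces with at most 14 nodes are handled by brute force. For larger ones, we take a lean decomposition and absorb its sides with at most two nodes. Rigidity then places each trisector inside a bag (see Appendix C for the proofs of this section).

**Lemma 6.1.** *For a brace $G$ with more than 14 nodes, we can compute in linear time a tree decomposition $(T,\beta)$ with the following properties.*

- *(a) Every adhesion $Z$ has four nodes, and every component of $G-Z$ has neighbourhood $Z$.*
- *(b) If $G$ is Pfaffian, every trisector $X$ lies in a bag. For each bag, at most one component of $G-X$ contains more than 16 of its nodes.*

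The *local graph* $H_t$ consists of $G[\beta(t)]$ and one *marker* node for each distinct adhesion $Z$ at $t$, adjacent to the four nodes of $Z$. For a tree edge $tu$, the *side* $S(t,u)$ consists of the nodes in the bags on the side of $u$, excluding the adhesion.

For a four-node set $X\subseteq\beta(t)$, a component $L$ of $H_t-X$ is *proper* unless it is the marker of $X$ itself. Let $K(L)$ be the union of $L\cap\beta(t)$ and all sides $S(t,u)$ whose marker lies in $L$.

**Lemma 6.2.** *Let $X$ be a four-node set contained in a bag. Then $L\mapsto K(L)$ is a bijection from the proper components of the graphs $H_t-X$, over all bags containing $X$, to the components of $G-X$.*

**Implementation.** In a Pfaffian brace, all but one of the components that a trisector leaves in a local graph have constant size. We list these by bounded searches, count them to recognise the trisectors, and peel off the cells. We then sign the cells and glue them back.

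**Theorem 6.3.** *In linear time we can compute a Pólya signing of a brace, or report that none exists.*

Theorem 2.1 follows from Theorems 4.5 and 6.3.

## 7 Finding an Even Cycle

If every perfect matching has few edges between the parts of a partition, binary search can determine the relevant ones. This confines the problem to one part (see Appendix D for the proofs of this section).

**Lemma 7.1 (Localisation).** *Let $F$ be a mixed graph with $m$ edges and a given perfect matching. Suppose its nodes are partitioned into $O(1)$ parts, and every perfect matching has $O(1)$ crossing edges, meaning edges between different parts. In $O(m\log m)$ time we can find one of the following:*

- *two perfect matchings of opposite sign, or*
- *a perfect matching $M'$ and a part $V_i$ such that $F[V_i]$, minus the ends of the crossing edges of $M'$, is mixed.*

We apply this around a central SCC, then a central brace, and then a central cell. Either the instance halves, or we arrive at a graph of the following form.

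**Lemma 7.2.** *Let $D$ be strongly connected and Pfaffian. Let $G_2$ be a brace in the decomposition of $G_1=G(D)$, and let $P$ be a planar cell of $G_2$. Let $U$ be the union of a subset of $V(P)$ and some components of $G_2-V(P)$. Then*
$$\operatorname{Exp}(U)=G_1\Big[\bigcup_{x\in U}S_x\Big]$$
*is Pfaffian.*

In such a graph, comparing the given signing with a Pólya signing exposes a cycle violating (2). This gives Theorem 2.2.

## 8 Conclusion

We showed that the even cycle problem has linear complexity, as do Pólya's problem and sign-nonsingularity once a perfect matching is known. The constants in Section 6 are large, and we make no claim of practical efficiency for that step. It remains open whether an even cycle can also be *reported* in linear time.

## A Omitted Tight Cut Proofs

**Proof of Lemma 4.2.** (a) A directed cycle inside $U\cup\{v\}$ or $W\cup\{v\}$ is a cycle of one contraction and has no arc in the other, so it satisfies (2).

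Any other cycle $Q$ visits $v$, then $U$, then $W$. Its images are cycles $Q_U,Q_W$ sharing only the arc from $U$ to $W$. Hence $|Q_U|+|Q_W|=|Q|+1$, and
$$\sigma(Q)\equiv(|Q_U|+1)+(|Q_W|+1)\equiv|Q|+1.$$

(b) Contraction preserves strong connectivity. For each $w\in W$ fix a path $P_w$ from $w$ to $v$, which necessarily avoids $U$. Given a Pólya signing $\sigma$, assign to the image in $D_U$ of an arc $(u,w)$ from $U$ to $W$ the value $\sigma(u,w)+\sigma(P_w)+|P_w|$. Keep all other values.

A cycle of $D_U$ uses at most one such arc. Inserting $P_w$ turns it into a cycle of $D$, which verifies (2). The argument for $D_W$ is symmetric. ∎

**Proof of Lemma 4.4.** (a) For a node $d$ with children, let $D_d$ be obtained by contracting $\Delta(c)$ into $c$ for each child $c$, and all other nodes into $d$. Process the dominator tree bottom-up. At each such $d\ne r$, split with $U$ equal to its children. This produces the digraphs $D_d$.

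The digraph $D_d-d$ is the river of $d$. Splitting off its SCCs at $d$, in topological order, produces the pieces.

(b) The first claim is the definition of $C$. Since $c'\notin\Delta(c)$, some path from $r$ to $c'$ avoids $c$, and therefore avoids all of $\Delta(c)$. Its image in $D_C$ avoids $c$.

(c) Consider an arc $e=(x,y)$. Let $z=y$ if $y$ is an ancestor of $x$, and otherwise let $z$ be the parent of $y$. Let $z=x_0,\dots,x_k=x$ be the tree path. Apart from loops, the images of $e$ are:

- the arc $(x_1,y)$ in $D_z$, or $(z,y)$ if $k=0$;
- the *upward* arc $(x_{i+1},x_i)$ in $D_{x_i}$, for each $0<i<k$.

One traversal of the tree, keeping the ancestors in an array, finds $z$ and $x_1$ for all arcs. Subtree sums of path-end marks determine which upward arcs exist, and there are fewer than $n$ distinct ones. An arc of $D_d$ has images in at most two pieces. Thus all pieces are built in linear time, using radix sort to merge parallel arcs.

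By Lemma 4.2(a), we may give $e$ the sum of the values of its images in all pieces. Its image in $D_z$ contributes at most two terms. Each upward arc lies in one piece, and their total is a difference of two prefix sums in the tree. This takes constant time per arc. ∎

**Proof of Theorem 4.5.** Apply Lemma 4.4 to $D$, and then to the reverse of each piece with its own root. Let $D''$ be a final piece, with directions restored, obtained from a first-pass piece $D'$.

By Lemma 4.4(b), deleting the root leaves $D''$ strongly connected. Also, for distinct non-root nodes $c,c'$, the node $c'$ reaches the root without using $c$.

In $D'$ some path from the root to $c'$ avoids $c$. The set contracted into $c$ in the second pass can be left only from $c$, and does not contain $c'$. So the path avoids that set, and its image in $D''$ avoids $c$.

Hence $D''$ stays strongly connected after deleting any one node. A nonempty node set $Y$ therefore has at least two out-neighbours outside $Y$, unless $Y$ and its out-neighbours cover $D''$. This is (1) for $G(D'')$. The claims on size and signings follow from Lemmas 4.2 and 4.4.

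In bipartite terms, a split sends every existing node to one side and creates two contraction nodes, which we link. These links form the tree, at constant cost per split. Expanding a contraction node preserves the colour difference of a tight set and the colour at which its leaving edges start. Thus the sets $S_x$ are tight in $G(D)$. ∎

## B Omitted Trisector Proofs

**Proof of Lemma 5.1.** (a) The set $N(S_A)\subseteq S_B\cup Z_B$ misses a node of $S'_B$. By (1) and symmetry,
$$|S_B|+|Z_B|\ge|N(S_A)|\ge|S_A|+2,\qquad |S_A|+|Z_A|\ge|N(S_B)|\ge|S_B|+2.$$
Adding gives $|Z|\ge4$. So equality holds throughout, which proves the claims.

(b) A side of one colour would have at least five neighbours, so both sides contain both colours.

Suppose $\{y\}$ is a component of $G-Z$, say with $y\in S_A$. Then $|Z_B|\ge3$, so (a) gives $|S_A|\ge2$. Moving $y$ to $S'$ leaves both colours on each side but changes $|S_A|-|S_B|$, contradicting (a).

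Every component thus contains both colours, and (a) applies to it. ∎

**Proof of Lemma 5.2.** (a) All degrees are at least three, so no component of $G-X$ is a single node. By Lemma 5.1(a), the set $K$ is balanced and $N(K)=X$.

Every nonempty $Y\subseteq K_A$ has at least $|Y|+2$ neighbours, all in $K\cup X$. At least $|Y|$ of them lie in $K$, and at least $|Y|+1$ lie in $K\cup\{b\}$. Also $a$ has a neighbour in $K$. Hall's theorem gives both matchings.

(b) Let $Y\subseteq A$ and $Y'\subseteq B$ be nonempty subsets of $K\cup X$ with no edge between them. They cannot both meet $X$, so by symmetry assume $Y\subseteq K$. Then $|N(Y)|\ge|Y|+2$, which gives $|Y|+|Y'|\le|K\cup X|/2-2$.

By (a), the rest of $G$ has a perfect matching, so (S2) applies. ∎

**Proof of Lemma 5.3.** Fix a perfect matching $M_K$ of $J[K]$. Let $M$ be a perfect matching of $J$, and let $X'\subseteq X_0$ be the nodes it matches into $K$.

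The set $X'$ is balanced, so both $X'$ and $X\setminus X'$ can be perfectly matched within the 4-cycle. By (S2), all perfect matchings of $J'[K\cup X']$ have the same sign. We may therefore replace $M$ on $K\cup X'$ by $M_K$ and a matching of $X'$, without changing its sign.

All perfect matchings containing $M_K$ have the same sign, because the signing of $J-K$ is Pólya. ∎

**Proof of Lemma 5.4.** By (1) and Hall's theorem, deleting the nodes of a 4-cycle leaves a perfect matching. So every 4-cycle has odd sum by (S1). The three 4-cycles of a $K_{2,3}$ cover each edge twice, so they cannot all be odd.

(a) Adding edges preserves (1), and $X$ remains a trisector. It therefore suffices to add one missing edge $ab$. Write $X=\{a,a',b,b'\}$, and fix a Pólya signing of $G$ and a component $K_1$ of $G-X$. By Lemma 5.2, the graph $G-a-b$ has a perfect matching $M$ that matches $K_1\cup\{a',b'\}$, and each other component, internally.

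Let $Q$ be an $M$-alternating cycle of $G-a-b$. It meets at most two components of $G-X$. If it meets two, it contains $a'$ and $b'$ but not the edge $a'b'$, so it uses their matching edges into $K_1$. In either case it avoids some component $K\ne K_1$.

Replace $M$ on $K$ by a perfect matching of $G[K\cup\{a,b\}]$. This gives a perfect matching of $G$ for which $Q$ alternates, so $Q$ satisfies the congruence in (S1). Hence the signing is Pólya on $G-a-b$. Choose the value of $ab$ so that the perfect matchings containing it have the same sign as the others.

(b) After the completion, a node outside $X$ with two neighbours in $X$ would create a $K_{2,3}$. The four nodes of $X$ thus have distinct neighbours in each component. ∎

**Proof of Lemma 5.5.** Let $X$ be the trisector, and assume $|X\cap S|\le|X\cap S'|$. Each component $K$ of $G-X$ is adjacent to all of $X$, so it meets $Z$. There are at least three components. Hence $|X\cap Z|\le1$, and so $|X\setminus S'|\le2$.

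Moreover, every component meets $Z$ exactly once, except that one component may meet it twice. In that exceptional case $X\cap Z=\emptyset$.

The neighbours of $K\cap S$ lie in $(K\cap Z)\cup(X\setminus S')$. Suppose this set has at most three nodes. Another component of $G-X$ contains both colours, so Lemma 5.1(a) shows that each component of $G[K\cap S]$ is a single node. That node is adjacent to three nodes of the set.

If $K\cap Z=\{z\}$, such a node would have two neighbours in $X$. So $K\cap S=\emptyset$ by Lemma 5.4(b). Each node of $X\cap S$ is then adjacent to $z$, which gives $|X\cap S|=1$.

If $|K\cap Z|=2$, the set of possible neighbours again has three nodes. Two nodes in $K\cap S$ would form a $K_{2,3}$ with them. Hence $|S|\le2$. ∎

**Proof of Lemma 5.6.** (a) By Lemmas 5.4(b) and 5.5, no trisector meets two components of another. Completing one trisector therefore leaves the components of all the others unchanged. Repeated use of Lemma 5.4(a) shows that $G^+$ is a Pfaffian brace.

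Let $K$ be a component of $G-X$, and suppose a trisector $X'$ meets $K$. Then $X'\subseteq K\cup X$. The set $V\setminus(K\cup X')$ is connected, since it consists of the nonempty set $X\setminus X'$ and the other components of $G-X$. So all components of $G-X'$, except the one containing this set, are proper subsets of $K$.

It follows that a smallest component, taken over all trisectors, meets no trisector. This provides $\rho$.

Now let $K,K'$ be distinct branches. If $N(K')$ meets $K$, the exceptional component above contains $\rho$, so $K'\subset K$. Symmetrically, if $N(K)$ meets $K'$, then $K\subset K'$. Otherwise the two connected sets are disjoint and non-adjacent.

(b) Let $X=N(K)$. An earlier branch is contained in $K$, or is disjoint from it and non-adjacent. In both cases it avoids $X$, and what remains of $K$ is $K^\circ$.

Let $K'$ be a maximal branch properly inside $K$, with $X'=N(K')$. By (a), the nonempty set $X'\setminus X$ lies in $K^\circ$. It is connected in $G^+$. Otherwise $X\cap X'$ would be two opposite nodes of the 4-cycle on $X'$, contradicting Lemma 5.4(b) for $G^+$.

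Paths in $K$ can thus be rerouted around each such $K'$. Hence $K^\circ$ is nonempty and connected, and all its remaining neighbours lie in $X$.

(c) At each deletion in (b), the node $\rho$ lies outside $K^\circ\cup X$. By Lemma 5.2(b), both the cell and the remaining graph are Pfaffian braces.

The components outside the cell of $K$ are the maximal branches properly inside $K$ and the other components of $G-N(K)$. Those outside the root cell are the maximal branches. This proves the description of $G^+-V(P)$.

A branch meeting the cell of $K$ contains $K$, and no branch meets the root cell. Hence no cell meets two components of $G-Y$, for any trisector $Y$ of $G$.

Finally, let $Y\subseteq V(P)$ be a trisector of $P$ or of $G$. By Lemma 5.4(b), deleting $Y$ from a 4-cycle of $P$ leaves a connected or empty set. Every component outside $P$ attaches to such a cycle. So distinct components of $P-Y$ lie in distinct components of $G^+-Y$.

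In both cases $Y$ is therefore a trisector of $G$, and the preceding observation shows that $P-Y$ is connected. In particular, $P$ has no trisector. ∎

## C Omitted Implementation Details

**Proof of Lemma 6.1.** Start with the decomposition $(T_0,\beta_0)$ of Theorem 3.1(d). Compute the sizes of all sides by counting each node at its topmost bag. Call a tree edge *thin* if one of its two sides has at most two nodes. Contract all thin edges, uniting their bags. The other edges keep their adhesions and sides, so Lemma 5.1(b) gives (a).

Suppose $G$ is Pfaffian and $X$ is a trisector. By Lemma 5.5, no remaining tree edge divides $X$. The subtrees of bags containing the individual nodes of $X$ therefore intersect pairwise. By the Helly property, some bag contains $X$.

Orient each thin edge from its small side to its large side. No tree node has two outgoing thin edges, since the large side of one would lie in the small side of the other. Each contracted subtree thus has a unique sink $t_0$. Every node added to $\beta_0(t_0)$ lies in a side $S(t_0,u)$ of size at most two. It has degree at least three, so it has at least two neighbours in $\beta_0(t_0)$.

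By Theorem 3.1(d), all but at most one component $K$ of $G-X$ satisfy $|\beta_0(t_0)\cap(K\cup X)|\le4$. An added node in such a $K$ is a common neighbour of two of these nodes. Each pair has at most two common neighbours, by Lemma 5.4. So the new bag has at most $4+2\binom42=16$ nodes in $K$. ∎

**Proof of Lemma 6.2.** The bags containing $X$ form a subtree $T_X$, whose edges are exactly those with adhesion $X$. The set $V\setminus X$ is partitioned into the sets $\beta(t)\setminus X$ with $t\in T_X$, and the sides $S(t,u)$ with $t\in T_X$ and $u\notin T_X$.

Such a side has an adhesion $Z\ne X$, which contains all its neighbours. By Lemma 6.1(a), the set $S(t,u)\cup(Z\setminus X)$ is connected. Replacing the side by the marker of $Z$ therefore preserves components. Every edge of $G-X$ not incident with such a side lies within a single bag of $T_X$. ∎

**Proof of Theorem 6.3.** We first describe the algorithm for a Pfaffian brace $G$ with more than 14 nodes.

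*Local graphs.* Outside its topmost bag, a node or edge occurs in a bag only within the parent adhesion. So the local graphs have linear total size. They can be built in linear time, using radix sort to identify equal adhesions and the edges within them.

Call a node set of $H_t$ *small* if it has at most $c=16+\binom{20}{4}$ nodes. A component of $H_t-X$ with at most 16 bag nodes is small, because its markers are distinct four-node subsets of at most 20 nodes. By Lemmas 6.1 and 6.2, a trisector leaves at most one component in $H_t$ that is not small.

*Listing small sets.* From each node of $H_t$, enumerate the small connected sets containing it that have at most four neighbours. To do so, repeatedly take an undecided neighbour of the current set, and branch on whether it joins the set or its boundary.

The depth is at most $c+4$, and an undecided neighbour is found by reading $O(1)$ adjacency entries. Thus each node lies in $O(1)$ such sets, and all are listed in linear time. Keep those whose neighbourhood is a balanced four-node set $X\subseteq\beta(t)$. Remove duplicates and group them by $(X,t)$, using radix sort.

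*Recognising trisectors.* For each pair $(X,t)$ found, count its proper small components. Add one if the small components do not exhaust $H_t-X$. Sum these counts over $t$. By Lemma 6.2, the sum is at most the number of components of $G-X$.

For a trisector, every pair $(X,t)$ with $X\subseteq\beta(t)$ is found. If several bags contain $X$, the marker of $X$ is a small component in each. If only one does, its local graph has at least two small components. The sum is thus exact for trisectors.

Hence the trisectors are precisely the sets with sum at least three. Build $G^+$ and choose $\rho$.

*Listing branches.* Root $T$ at a bag containing $\rho$. Let $\rho_t$ be $\rho$ at the root, and the marker of the parent adhesion elsewhere. For a proper component $L$, we have $\rho\in K(L)$ iff $\rho_t\in L$. So the branches correspond to the proper components avoiding $\rho_t$.

The small ones are already listed. If such a component of $H_t-X$ is not small, then $\rho_t$ lies in a small component of $H_t-X$. This happens for only $O(1)$ sets $X$ per bag, and for each we search all of $H_t$.

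We thus list $L$ for every branch $K(L)$ in linear total time. The sizes $|K(L)|$ follow from the sizes of the sides, and we bucket sort by them. Weighted sizes can be computed in the same way.

*Peeling.* For each branch $K=K(L)$ in this order, with $X=N(K)$, choose an undeleted node of $L\cap\beta(t)$. Search from it in the current graph minus $X$. By Lemma 5.6(b), this finds $K^\circ$. Output the cell and delete $K^\circ$. Only the adjacency lists of deleted nodes are scanned, so the total time is linear.

We must show that an undeleted starting node exists. The proper component $L$ contains some bag node $s$. If $s$ was deleted, it lies in a maximal branch $K'\subsetneq K$. Put $X'=N(K')$.

Suppose $X'\not\subseteq\beta(t)$. Let $tu$ be the first edge towards a bag containing $X'$, and let $Z\ne X'$ be its adhesion. The set $S(u,t)\cup(Z\setminus X')$ is connected, avoids $X'$, and contains $\beta(t)\setminus X'$. So $K'$ contains both $s$ and a node of $X\setminus X'$, contradicting $K'\subset K$.

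Hence $X'\subseteq\beta(t)$. Any node of $X'\setminus X$ lies in $K^\circ\cap\beta(t)\subseteq L$, as required.

*Signing.* By Lemma 5.6(c) and Theorem 3.1(a), every cell is planar. The Heawood graph is excluded because a cell either equals $G$ or contains a 4-cycle. Sign the cells by Theorem 3.1(b).

Restore them in reverse order. The attaching 4-cycle has odd sum on both sides, so at most four flips in the new cell make the signings agree. Lemma 5.3 gives a Pólya signing of $G^+$, which we restrict to $G$.

*Arbitrary braces.* Run the same steps, which still take linear time. Reject if $\rho$ or a starting node does not exist, a node of the current $X$ was deleted, a search reaches $\rho$, or a cell is nonplanar. A Pfaffian brace is never rejected.

If no rejection occurs, each peeling step separates a brace along a 4-cycle, with both sides nonempty. Lemmas 5.2–5.4 then justify the gluing without any further assumption on $G$. So the output is a Pólya signing. ∎

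**Proof of Theorem 2.1.** Write the graph as $G(D)$. Arcs between SCCs lie on no directed cycle, so we treat each SCC separately. Theorems 4.5 and 6.3 give (a).

For (b), let $\sigma$ be the given signing. Reject if there is no Pólya signing, and otherwise let $\tau$ be one. By (2), $\sigma$ is Pólya iff $\delta=\sigma+\tau$ sums to zero on every directed cycle.

In each SCC, let $p(v)$ be the sum of $\delta$ along the path to $v$ in a spanning out-tree. If every arc satisfies $\delta(u,v)=p(u)+p(v)$, all cycles sum to zero.

Otherwise there are two walks from the root to some $v$ with different sums. Appending the same return path to both gives a closed walk of odd sum and length $O(n)$. Decomposing it into cycles yields, in linear time, a cycle on which $\sigma$ violates (2).

The even cycle problem is the case $\sigma=0$. ∎

## D Omitted Search Proofs

**Proof of Lemma 7.1.** Always retain the given matching $M$ and all non-crossing edges, so that Theorem 2.1(b) can test whether a subgraph is mixed. Put the other edges in a list, and let $E_0=\emptyset$.

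By binary search, find the shortest prefix of the list that gives a mixed graph together with $E_0$ and the retained edges. If it is empty, stop. Otherwise move its last edge to $E_0$, discard all later edges, and repeat.

Every edge of the final $E_0$ is necessary. So a remaining perfect matching with sign opposite to $M$ contains all of $E_0$. Hence $|E_0|=O(1)$, and we made $O(\log m)$ tests.

Only $O(1)$ crossing edges remain. For each subset of them, find a perfect matching with exactly these crossing edges, if one exists. Starting from $M$, this takes $O(1)$ augmentations. For each matching found, test all parts with the ends of its crossing edges deleted.

If one of these graphs is mixed, return it. Otherwise the sign of a perfect matching depends only on its crossing edges. Two of the matchings found then have opposite signs. ∎

**Proof of Lemma 7.2.** We first give $P[U\cap V(P)]$ a Pólya signing in which every trisector of $G_2$ contained in it has odd sum. If $V(P)\subseteq U$, any Pólya signing of $P$ works.

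Otherwise embed $P$ with an omitted node on the outer face. A trisector $X\subseteq U\cap V(P)$ induces a cycle, and $P-X$ is connected by the proof of Lemma 5.6(c). So $X$ bounds an inner face, which survives the deletion of the omitted nodes. Apply Theorem 3.1(b).

Next add the components $K\subseteq U$ of $G_2-V(P)$ one at a time. With $X=N(K)$, the graph $G_2^+[K\cup X]$ is a Pfaffian brace. The set $X\cap U$ induces a forest or a 4-cycle of odd sum, so flips make the signings agree on it. By Lemma 5.3, the graph $G_2^+[U]$ is Pfaffian, and so is $G_2[U]$.

We may assume that $\operatorname{Exp}(U)$ has a perfect matching. Expand the nodes $x\in U$ one at a time. Each intermediate graph has a perfect matching, and the newly expanded set $S_x$ is tight in it.

Contracting $S_x$ gives the previous graph. Contracting its complement gives a spanning subgraph of the corresponding contraction of $G_1$, which is Pfaffian by Lemma 4.2(b). So the new graph is Pfaffian by Lemma 4.2(a), or trivially if one side is a single node. ∎

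**Proof of Theorem 2.2.** Let $F$ be mixed, with $m$ edges and perfect matching $M$. Weight each node by its degree in $F$. Call a set *light* if it induces at most $m/2$ edges. Single nodes and sets of weight at most $m$ are light.

We apply Lemma 7.1 a constant number of times. If it returns opposite matchings, we stop. If it returns a light part, we recurse on that mixed graph. In each case, the answer extends to $F$ using the matchings recorded along the way. The steps below describe how to continue otherwise.

*Step 1: reaching a Pfaffian graph with two nodes deleted.* Order the edges outside $M$. By binary search, find a subgraph $G'\supseteq M$ that is not mixed, and an edge $ab$ such that $G'+ab$ is mixed.

Some perfect matching containing $ab$ has sign opposite to $M$. Compute any perfect matching of $G'+ab$ containing $ab$, by one augmentation. If its sign is opposite to $M$, stop. Otherwise $G'-a-b$ is mixed, while $G'$ is Pfaffian.

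*Step 2: a central SCC.* Order the SCCs of the digraph of $(G',M)$ topologically. Choose one such that the union of the earlier SCCs and the union of the later SCCs both have weight at most $m$.

Each union is balanced, and all edges of $G'$ leaving it start in one colour. By counting, a perfect matching of $G'-a-b$ has at most two edges leaving it. Apply Lemma 7.1 to the three parts. We continue with a mixed graph $G_1-R$, where $G_1$ is the Pfaffian graph of the chosen SCC and $|R|=O(1)$.

*Step 3: a central brace.* Let $G_2$ be a weighted centroid of the tree of Theorem 4.5 for $G_1$. Every $S_x$ with $x\in V(G_2)$ is light. A perfect matching of $G_1-R$ has at most $1+|R|$ edges leaving $S_x$.

If $G_2$ has at most 14 nodes, use all sets $S_x\setminus R$ as parts. They are all light, so this round ends.

Otherwise use as parts the sets $S_x\setminus R$ for which $S_x$ meets $R$, and the remainder. If the remainder is returned, it has lost $O(1)$ further nodes. Each is a majority node of its set $S_x$.

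Since a perfect matching exists, each affected set has lost exactly one node. What remains of it is matched internally by every perfect matching. Apply Lemma 7.1 again, with these sets as separate parts. We continue with a mixed graph $\operatorname{Exp}(U_1)$, where $U_1$ omits $O(1)$ nodes of $G_2$.

*Step 4: a central cell.* Give each node $x$ of $G_2$ the weight of $S_x$. Let $P$ be the cell of the smallest branch of weight more than $m$, or the root cell if there is none. The cell $P$ is planar, and every component of $G_2-V(P)$ has weight at most $m$.

Only $O(1)$ of these components $K$ are not contained in $U_1$. Use the expansions of the sets $K\cap U_1$ as parts, together with the remainder. A crossing edge ends in some $S_x$ with $x\in N(K)$, and exactly one matching edge leaves each such set. So there are at most four crossing edges per component.

Apply Lemma 7.1, and then separate the affected sets $S_x$ as in Step 3. All the affected nodes $x$ lie in $P$. We continue with a mixed graph $\operatorname{Exp}(U_2)$, where $U_2$ has the form required by Lemma 7.2.

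This graph is Pfaffian. The proof of Theorem 2.1(b) finds a cycle violating (2) in linear time. Exchanging along it gives a perfect matching of the opposite sign.

The running time satisfies $T(m)\le T(m/2)+O(m\log m)$, so it is $O(m\log m)$.

Finally, for a digraph $D$, apply this to $G(D)$ with the zero signing. One of the two matchings has sign opposite to $M=\{v^+v^-:v\in V\}$. Its symmetric difference with $M$ contains an alternating cycle of length $2\ell$ with $\ell$ even, which is a directed cycle of length $\ell$ in $D$. ∎
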